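\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\ff}{\underline{f}}
\newcommand{\trdeg}{\operatorname{tr.deg.}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Algebraic independence of the values of Mahler functions\\
in several bases at an arbitrary complex point}
\author{Claude}
\date{Autonomous unpublished manuscript}
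\maketitle

\begin{abstract}
We prove the analogue of Schanuel's conjecture for the values at one complex
point of Mahler functions in any number of bases. Consider linear Mahler
systems in pairwise multiplicatively independent bases, with solutions of
transcendence degrees $t_1,\dots,t_b$. We show that every regular point $y$ of
the unit disc, algebraic or not, generates with the values at $y$ a field of
transcendence degree at least $t_1+\dots+t_b$. This bound is best possible, and
it comes with a polynomial measure of algebraic independence.

As an application, we obtain an analogue of Shapiro's conjecture: two non-zero
Mahler functions in multiplicatively independent bases have only finitely many
common zeros, and all of them are algebraic.
\end{abstract}

\section{Introduction}

In this paper we study the values, at an arbitrary complex point, of the
solutions to a finite family of functional systems
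\begin{equation}\label{system}
 \ff_i(z)=A_i(z)\,\ff_i(z^{q_i}),\qquad i=1,\dots,b.
\end{equation}
Here $q_i\geq2$ is an integer, $A_i\in{\rm GL}_{m_i}(\Qb(z))$ and
$\ff_i\in\Qb[[z]]^{m_i}$. The components of $\ff_i$ are called \emph{Mahler
functions in base $q_i$}. They are meromorphic in the open unit disc. The
generating series of a $q$-automatic sequence of algebraic numbers is a Mahler
function in base $q$.

A point $y$ with $0<|y|<1$ is \emph{regular} if each $A_i$ is defined and
invertible at $y^{q_i^k}$ for all $k\geq0$. The $\ff_i$ are holomorphic at
regular points, and every transcendental point of the disc is regular. We put
\begin{equation}\label{def_t}
 t_i:=\trdeg_{\Qb(z)}\Qb(z,\ff_i(z)),\qquad t:=t_1+\dots+t_b .
\end{equation}

Values at \emph{algebraic} points are now well understood. For one system,
Nishioka~\cite{Ni90a} proved that the values at a regular algebraic point have
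transcendence degree $t_1$. The relations between them were described by
Philippon~\cite{Ph15} and by Adamczewski and Faverjon~\cite{AF17}. The case of
several bases is tied to Cobham's theorem on automatic sequences
(see~\cite{AB17}) and remained open much longer. After partial results of
Nishioka~\cite{Ni94} and Masser~\cite{Mas99}, it was settled by Adamczewski and
Faverjon~\cite{AF26a,AF26c}, who also allow several algebraic points. For
recent quantitative results, see~\cite{AF26b}.

At a \emph{transcendental} point a Mahler function may well vanish. The
statement to expect is the one suggested by Schanuel's conjecture: the field
generated by $y$ and the values should have transcendence degree at least $t$.
In other words, evaluation at $y$ should create at most one independent
relation. For one system of algebraically independent functions,
Amou~\cite{Am91} obtained the lower bound $\lfloor (t+1)/2\rfloor$.
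Zorin~\cite[Theorem~6 and Corollary~8]{Zo13}, using Philippon's theory of
$K$-functions~\cite{Ph98}, obtained $t-1$ for one system, together with a
measure. For several bases we know of no earlier bound, except those given by
applying these results to a single system. Even for $\sum z^{2^k}$ and
$\sum z^{3^k}$, they do not exclude a common zero other than $0$.

We prove the expected statement for any number of bases.

\medskip
\noindent{\bf Theorem.} {\it If $q_1,\dots,q_b$ are pairwise multiplicatively
independent, then at every regular point $y\in\C$,}
$$
 \trdeg_{\Q}\Q\bigl(y,\ff_1(y),\dots,\ff_b(y)\bigr)\geq t_1+\dots+t_b .
$$

Shapiro's conjecture asserts that two exponential polynomials with infinitely
many common zeros have a common factor. It is a consequence of Schanuel's
conjecture~\cite{DMT14}. In the same spirit, we deduce that Mahler functions in
multiplicatively independent bases have only finitely many common zeros.

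The two existing approaches do not apply directly. The criterion used
in~\cite{Zo13} needs upper and lower bounds of the same order for the auxiliary
values. These come from an optimal multiplicity estimate and from the orbit of
$y$ under a single map $z\mapsto z^q$. The method of~\cite{AF26a} ends with
Liouville's inequality, so it needs an algebraic point.

We borrow one idea from each. As in~\cite{Ph98,Zo13}, we use the fact that the
relevant polynomials in $z$ have a large degree but very small coefficients. As
in~\cite{LvdP82,AF23,AF26a}, the entries of the iterated matrices serve as
variables of the auxiliary polynomial. The use of $S$-unit equations to
separate bases goes back to~\cite{Ni94}. Three further ingredients are needed.
\begin{itemize}
\item The Zariski closure of the sequence of iterated matrices is replaced by
an approximate notion of algebraic dependence. This gives non-vanishing
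although the degree of the auxiliary polynomial is unbounded.
\item The auxiliary polynomial is a Laurent polynomial whose exponents lie in a
thin slab. A function of $b$ variables is then made small at the cost of a
function of one variable.
\item A variant of Gelfond's criterion reaches a contradiction from a very weak
lower bound for a single polynomial.
\end{itemize}
The method is limited to one transcendental parameter. It does not give the
corresponding statement for several unrelated transcendental points.

The results and some examples are stated in Section~\ref{s_results}, and the
application to common zeros is in Section~\ref{s_zeros}.
Section~\ref{s_criterion} contains the criterion, and Section~\ref{s_rank} the
approximate notion of dependence. The polynomials to which the criterion is
applied are built in Section~\ref{s_PS}. The main theorems are proved in
Section~\ref{s_proofs}.

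\section{Notations and Results}\label{s_results}

The \emph{length} $\|P\|$ of a polynomial or Laurent polynomial is the sum of
the absolute values of its coefficients. The \emph{size} of a non-zero
polynomial $P$ over $\Z$ is
$$
 s(P):=\deg P+\log\|P\|,
$$
where $\deg$ is the total degree, and $s(0):=0$. The \emph{house} of an
algebraic number is the largest absolute value of its conjugates. We write
$\N=\{0,1,\dots\}$, and $|a|=\sum|a_i|$ for a vector of integers.

\begin{theorem}\label{thm_main}
Let $\ff_1,\dots,\ff_b$ satisfy~\eqref{system}, where $q_1,\dots,q_b$ are
pairwise multiplicatively independent, and let $t$ be given by~\eqref{def_t}.
For every regular point $y\in\C$,
$$
 \trdeg_{\Q}\Q\bigl(y,\ff_1(y),\dots,\ff_b(y)\bigr)\geq t .
$$
\end{theorem}

For algebraic $y$ this is a theorem of Nishioka ($b=1$) and of Adamczewski and
Faverjon ($b\geq2$). Our proof covers that case too and does not use their
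theorems. It gives the following quantitative statement.

\begin{theorem}\label{thm_measure}
Under the same assumptions there is a constant $\tau>0$ with the following
property. For every real $\sigma\geq2$ one can choose $t$ entries
$x_1,\dots,x_t$ of the tuple $(y,\ff_1(y),\dots,\ff_b(y))$ such that
$$
 |P(x_1,\dots,x_t)|\geq\exp(-\sigma^{\tau})
$$
for all non-zero $P\in\Z[X_1,\dots,X_t]$ with $s(P)\leq\sigma$.
\end{theorem}

No Diophantine condition is imposed on $y$. The proof does not provide a value
of $\tau$.

\begin{remark}\label{rem_sharp}
Let $y$ be transcendental. Evaluation at $y$ is then a homomorphism on the
domain $\Qb(z)[\ff_i]$, whose dimension is $t_i$. Hence
\begin{equation}\label{upper}
 \trdeg_{\Qb(y)}\Qb(y,\ff_i(y))\leq t_i,
\end{equation}
and the inequality is strict if the evaluation is not injective. So equality
holds in Theorem~\ref{thm_main} as soon as one non-constant component of one
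$\ff_i$ takes an algebraic value at $y$.
\end{remark}

\begin{remark}
Systems with multiplicatively dependent bases can be iterated until they have
the same base, and then merged. Therefore, for arbitrary $q_1,\dots,q_b$,
Theorem~\ref{thm_main} holds with $t$ replaced by
$\trdeg_{\Qb(z)}\Qb(z,\ff_1,\dots,\ff_b)$.
\end{remark}

The next statement makes no reference to systems.

\begin{corollary}\label{cor_one}
Let $f_1,\dots,f_b$ be Mahler functions in pairwise multiplicatively
independent bases, each of them transcendental over $\Qb(z)$. For every
transcendental $y$ with $|y|<1$, at least $b$ of the numbers
$y,f_1(y),\dots,f_b(y)$ are algebraically independent.
\end{corollary}

\begin{proof}
Let $f_i$ be a component of $\ff_i$. The field $\Qb(y,\ff_i(y))$ has
transcendence degree at most $t_i-1$ over $\Qb(y,f_i(y))$. Indeed, this follows
from~\eqref{upper} if $f_i(y)$ is transcendental over $\Qb(y)$. Otherwise the
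evaluation is not injective, and~\eqref{upper} is strict. Thus
Theorem~\ref{thm_main} gives
$t\leq\trdeg_\Q\Q(y,f_1(y),\dots,f_b(y))+t-b$.
\end{proof}

\begin{example}\label{ex_Fredholm}
Let $F_q(z)=\sum_{k\geq0}z^{q^k}$, where $q\geq2$ is not a perfect power. These
bases are pairwise multiplicatively independent. With $\vartheta=z\,d/dz$ we
have
$$
 (\vartheta^jF_q)(z)=z+q^j(\vartheta^jF_q)(z^q).
$$
So $(1,F_q,\vartheta F_q,\dots,\vartheta^nF_q)$ satisfies a system for which
all points of the punctured disc are regular. The derivatives of $F_q$ are
algebraically independent over $\C(z)$~\cite{Mah30}. Hence, for every $y$ with
$0<|y|<1$, any finite subfamily of
$$
 y,\qquad F_q^{(j)}(y)\quad(q\text{ as above},\ j\geq0)
$$
becomes algebraically independent after the removal of at most one member.

Each $F_q$ has infinitely many zeros~\cite{Mu81}. If $y\neq0$ is a zero of
$F_2$, then $y$ and all the numbers $F_q^{(j)}(y)$ with $(q,j)\neq(2,0)$ are
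algebraically independent. Moreover, by Theorem~\ref{thm_measure} applied to
$(1,F_2)$ and $(1,F_3)$, we have $|P(y,F_3(y))|\geq\exp(-s(P)^\tau)$ for all
integer polynomials $P$ of sufficiently large size.
\end{example}

\begin{example}
The Komornik--Loreti constant $\beta=1.787\ldots$ is the base in which the
Thue--Morse sequence is an expansion of $1$. It is transcendental~\cite{AC00}.
For each odd prime $p$, choose a $p$-automatic sequence of integers
$(a_{p,n})_{n\geq0}$ which is not ultimately periodic. Its generating series is
transcendental. Corollary~\ref{cor_one} at $y=1/\beta$ shows that the numbers
$$
 \beta,\qquad \sum_{n\geq0}a_{p,n}\beta^{-n}\quad(p=3,5,7,11,\dots)
$$
are algebraically independent.
\end{example}

\section{An application to common zeros of Mahler functions}\label{s_zeros}

\begin{theorem}\label{thm_zeros}
Let $f_1$ and $f_2$ be non-zero Mahler functions in multiplicatively
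independent bases $q_1$ and $q_2$. Then they have only finitely many common
zeros in the open unit disc, and all of them are algebraic.
\end{theorem}

\begin{proof}
Let $f_i$ be the first component of a solution $\ff_i$ of~\eqref{system}, and
let $y\neq0$ be a common zero.

If $y$ is transcendental, then~\eqref{upper} is strict for $i=1,2$. The field
$\Q(y,\ff_1(y),\ff_2(y))$ then has transcendence degree at most
$1+(t_1-1)+(t_2-1)$, which contradicts Theorem~\ref{thm_main}. So $y$ is
algebraic.

Suppose that $y$ is regular for the first system. Let
$V\subset\mathbb{A}^{1+m_1}$ be the irreducible variety over $\Qb$ with generic
point $(z,\ff_1(z))$. It has dimension $t_1+1$. Since $f_1\neq0$, the subset
$Z\subset V$ where the coordinate corresponding to $f_1$ vanishes has dimension
at most $t_1$. It contains $(y,\ff_1(y))$. By Theorem~\ref{thm_main} with
$b=1$, this is a generic point of a component of $Z$. The coordinate $z$ is
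therefore constant, equal to $y$, on that component. This leaves finitely many
possibilities for $y$. The same holds if $y$ is regular for the second system.

In the remaining case $y^{q_1^k}=z_1$ and $y^{q_2^l}=z_2$ for some $k,l\geq0$,
where $z_i$ is one of the finitely many points of the punctured disc at which
$A_i$ is undefined or not invertible. Then
$q_1^k/q_2^l=\log|z_1|/\log|z_2|$. By multiplicative independence, $(z_1,z_2)$
determines $(k,l)$, so again there are finitely many possibilities for $y$.
\end{proof}

\section{Criterion for polynomials of small length}\label{s_criterion}

For an algebraic number $\eta$, let $d(\eta)$ be its degree and $\mu(\eta)$ the
logarithm of the Mahler measure of its minimal polynomial over $\Z$. If
$\eta\neq0$, then $\mu(\eta)\geq\log(1/|\eta|)$. If $\eta$ is a root of
multiplicity $k$ of a non-zero $R\in\Z[z]$, then
\begin{equation}\label{root}
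 k\,d(\eta)\leq\deg R,\qquad k\,\mu(\eta)\leq\log\|R\|.
\end{equation}
Liouville's inequality states that if $S\in\Z[z]$ and $S(\eta)\neq0$, then
\begin{equation}\label{Liouville}
 \log|S(\eta)|\geq-d(\eta)\log\|S\|-\mu(\eta)\deg S .
\end{equation}

The following proposition is a finite form of Gelfond's criterion~\cite{Ge60}.
We include the proof because we need it when $\log\|R_j\|$ is much smaller than
$\deg R_j$.

\begin{proposition}\label{prop_Gelfond}
Let $0<|y|<1$. There is a constant $C_0=C_0(y)$ with the following property.
Let $J\in\N$, $\Delta_0\geq1$, $\Delta_j=2^j\Delta_0$ and
$h\geq\max(1,\log\Delta_J)$. Let $R_0,\dots,R_J\in\Z[z]$ be non-zero
polynomials such that
$$
 \deg R_j\leq\Delta_j,\qquad \log\|R_j\|\leq h,\qquad
 |R_j(y)|\leq\exp(-C_0h\Delta_j).
$$
Then $|R_0(y)|\leq\exp(2h-\Delta_J)$.
\end{proposition}

\begin{proof}
Put $\rho=(1+|y|)/2$ and $\gamma=\log(1/\rho)$. Choose
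$C_0\geq\max(12,4+1/\gamma)$ with $e^{-C_0}<\min(|y|,\rho-|y|)$. No $R_j$ is
constant, because $|R_j(y)|<1$. Let $\varepsilon_j$ be the distance from $y$ to
the set of roots of $R_j$. We shall show that all the $\varepsilon_j$ are
equal.

Fix $j$. Let $\eta$ be a root of $R_j$ at distance $\varepsilon_j$ from $y$,
and let $k$ be its multiplicity. From
$\varepsilon_j^{\deg R_j}\leq|R_j(y)|$ we get $\varepsilon_j\leq e^{-C_0}$.
Hence $0<|\eta|<\rho$ and $\mu(\eta)\geq\gamma$. Put $T=h\Delta_j/k$.
By~\eqref{root},
\begin{equation}\label{T}
 d(\eta)h\leq T,\qquad \mu(\eta)\Delta_j\leq T,
 \qquad\text{so that}\qquad T\geq\max(h,\gamma\Delta_j).
\end{equation}

The polynomial $S=R_j^{(k)}/k!$ lies in $\Z[z]$, has length at most
$\Delta_j^ke^h$, and does not vanish at $\eta$. By~\eqref{root}
and~\eqref{Liouville}, $\log|S(\eta)|\geq-3h\Delta_j$. Every other root $\eta'$
of $R_j$ satisfies $|\eta-\eta'|\leq2|y-\eta'|$. Hence
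$|R_j(y)|\geq\varepsilon_j^k\,2^{-\Delta_j}|S(\eta)|$, and
\begin{equation}\label{eps}
 \varepsilon_j\leq\exp\bigl(-(C_0-4)T\bigr).
\end{equation}

Now let $R=R_{j'}$ with $|j'-j|=1$. Its derivative is bounded by
$\Delta_Je^h\leq e^{2h}$ on the unit disc. So
$$
 |R(\eta)|\leq|R(y)|+e^{2h}\varepsilon_j
 \leq e^{-C_0T/2}+e^{-(C_0-6)T}<e^{-3T}.
$$
If $R(\eta)$ were non-zero, \eqref{Liouville} and~\eqref{T} would give
$|R(\eta)|\geq e^{-3T}$. Thus $R(\eta)=0$ and
$\varepsilon_{j'}\leq\varepsilon_j$.

By symmetry, $\varepsilon_0=\dots=\varepsilon_J$. The bounds~\eqref{T}
and~\eqref{eps} for $j=J$ give $\varepsilon_J\leq e^{-\Delta_J}$. Finally
$|R_0(y)|\leq e^{2h}\varepsilon_0$.
\end{proof}

\section{Asymptotic independence}\label{s_rank}

Fix a sequence of real numbers $L=L(\nu)\geq2$ tending to infinity, and a
non-principal ultrafilter on the set of indices $\nu$. From now on numbers and
polynomials may depend on $\nu$, which is omitted from the notation. Every
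equality or inequality is asserted for \emph{almost all} $\nu$, that is, on a
set belonging to the ultrafilter. The ultrafilter only serves to ensure that an
assertion either holds for almost all $\nu$ or fails for almost all $\nu$. The
systems~\eqref{system}, the point $y$, the number of entries of each tuple and
all \emph{constants} are independent of $\nu$. The letters $c$ and $C$ denote
positive constants which may change from line to line.

\begin{definition}
A positive number $\delta$ is \emph{slow} if $\delta\leq L^{\varepsilon}$ for
every constant $\varepsilon>0$. A complex number $x$ is \emph{moderate} if
$|x|\leq e^{\delta L}$ for some slow $\delta$. It is \emph{negligible} if
$|x|\leq e^{-\delta L}$ for every slow $\delta$. A polynomial over $\Z$ is
\emph{small} if its size is bounded by a slow number.
\end{definition}

Constants and $\log L$ are slow, and so are sums and products of slow numbers.
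A small polynomial takes a moderate value at a tuple of moderate numbers. The
product of a moderate number and a negligible one is negligible. A number is
not negligible if and only if it has a moderate inverse.

\begin{definition}
Let $v=(v_1,\dots,v_p)$ be a tuple of moderate numbers. It is
\emph{independent} if there is no non-zero small $P\in\Z[X_1,\dots,X_p]$ for
which $P(v)$ is negligible. The \emph{rank} $\rk(v)$ is the largest number of
entries of an independent subtuple.

The entry $v_j$ is \emph{tied} if there is a small polynomial
$E_j\in\Z[X_1,\dots,X_j]$, with leading coefficient
$\Lambda_j\in\Z[X_1,\dots,X_{j-1}]$ with respect to $X_j$, such that $E_j(v)$
is negligible and $\Lambda_j(v)$ is not. Otherwise $v_j$ is \emph{free}.
\end{definition}

The rank does not depend on the order of the entries, and it does not decrease
when entries are added. A tied entry remains tied when entries are inserted.

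\begin{lemma}\label{lem_reduction}
Let $v$ be a tuple of $p$ moderate numbers. There is a slow integer $\delta$
with the following property. For every slow integer $D$, there exist a number
$\lambda$ with $|\lambda|\geq e^{-\delta DL}$ and polynomials
$P_\alpha\in\Z[X_1,\dots,X_p]$, indexed by the $\alpha\in\N^p$ with
$|\alpha|\leq D$, such that
\begin{enumerate}
\item $s(P_\alpha)\leq\delta D$, and $\deg_{X_j}P_\alpha<\delta$ whenever $v_j$
is tied;
\item $\max_\alpha|\lambda v^\alpha-P_\alpha(v)|$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a slow integer $\delta_0$ such that $s(E_j)\leq\delta_0$ and
$|\Lambda_j(v)|\geq e^{-\delta_0L}$ for all tied $v_j$. The degree $d_j$ of
$E_j$ in $X_j$ is positive, since otherwise $E_j=\Lambda_j$.

Let $P$ be a polynomial of degree $k$ in $X_j$, with leading coefficient
$\Lambda$. One step of division by $E_j$ replaces $P$ by
$$
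 \Lambda_jP-X_j^{k-d_j}\Lambda E_j\quad\text{if }k\geq d_j,
 \qquad\text{and by}\qquad \Lambda_jP\quad\text{otherwise.}
$$
This increases the size by at most $\delta_0+1$, and does not increase the
degree in any $X_i$ with $i>j$. If $s(P)\leq D'$ with $D'$ an integer, then
$D'$ steps produce a polynomial of degree less than $d_j$ in $X_j$ and of size
at most $(\delta_0+2)D'$.

Start from $X^\alpha$ and treat the tied entries in decreasing order of $j$,
using successively $D$, $(\delta_0+2)D$, $(\delta_0+2)^2D,\dots$ steps. Let
$P_\alpha$ be the result, and let $\lambda$ be the product of the factors
$\Lambda_j(v)$ over all the steps. It does not depend on $\alpha$. The first
assertion and the bound for $\lambda$ hold with $\delta=(\delta_0+2)^{p+1}$.
The difference $\lambda v^\alpha-P_\alpha(v)$ is a sum with at most one term
for each step. Each term is the product of some $E_j(v)$ and of a number which
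is moderate uniformly in $\alpha$. The number of steps is slow, so the second
assertion follows.
\end{proof}

We use Siegel's lemma in the following form. Let $K$ be a number field.
Consider homogeneous linear equations with coefficients in $\OK$ of house at
most $H$, where $H\geq1$. If the number $\mathcal N$ of unknowns is at least
$2[K:\Q]$ times the number of equations, then there is a non-zero solution in
rational integers of absolute value at most $C_K\mathcal NH$.

\begin{proposition}\label{prop_rank}
The free entries of a tuple $v$ of moderate numbers form an independent tuple,
and their number is $\rk(v)$.
\end{proposition}

\begin{proof}
The empty tuple is independent. Let $v_j$ be free, and assume that the free
entries before it form an independent tuple $v'$. If $P(v',v_j)$ is negligible
for a non-zero small $P$, then the leading coefficient of $P$ with respect to
$X_j$ is not negligible at $v'$. So $v_j$ is tied, a contradiction. This proves
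the first assertion by induction.

Let $\rho$ be the number of free entries, and consider any $\rho+1$ entries of
$v$. Apply Lemma~\ref{lem_reduction} with $D=2(\rho+1)!\,(2\delta)^p$. At least
$D^{\rho+1}/(\rho+1)!$ exponents $\alpha$ with $|\alpha|\leq D$ are supported
on these entries. The polynomials $P_\alpha$ involve altogether at most
$$
 (\delta D+1)^\rho\,\delta^{p-\rho}\leq(2\delta)^pD^\rho
$$
monomials. Siegel's lemma gives a non-zero small polynomial
$P=\sum p_\alpha X^\alpha$ in the chosen variables such that
$\sum p_\alpha P_\alpha=0$. Then $\lambda P(v)$ is negligible, and so is
$P(v)$. Hence these $\rho+1$ entries are not independent.
\end{proof}

\section{Polynomial sequences}\label{s_PS}

We keep the conventions of Section~\ref{s_rank} and the assumptions of
Theorem~\ref{thm_main}. The aim of this section is Proposition~\ref{prop_R}.

Put $q=\max q_i$, and let $L_i=q_i^{k_i}$ be the least power of $q_i$ which is
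at least $L$. Thus $L\leq L_i<qL$ and $k_i\leq C\log L$. Define the
\emph{weight} of $a\in\Z^b$ by
$$
 w(a):=a_1L_1+\dots+a_bL_b .
$$
Let $U=(U_1,\dots,U_b)$ be independent variables. For each $i$ choose $t_i$
components of $\ff_i(U_i)$ which are algebraically independent over
$\Qb(U_i)$. Together they form a tuple $g(U)$ of $t$ power series. We put
$$
 u:=(y^{L_1},\dots,y^{L_b}),\qquad \xi:=g(u),\qquad
 \theta:=(\ff_1(y),\dots,\ff_b(y)).
$$
All these numbers are bounded, hence moderate. Note that $u^a=y^{w(a)}$.

We need two known results. The first is Nishioka's multiplicity estimate.

\begin{theorem}[{\cite{Ni90b}, \cite[Theorem~4.3]{Ni96}}]\label{thm_Nishioka}
There is a constant $C$ such that, for every
$P\in\C[z,X_1,\dots,X_{m_i}]$ of degree at most $D$, where $D\geq1$, the series
$P(z,\ff_i(z))$ either is zero or vanishes at $z=0$ to order at most
$CD^{m_i+1}$.
\end{theorem}

The second is a consequence of the Subspace Theorem, due to Evertse.

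\begin{theorem}[{\cite[Corollary~1]{Ev84}}]\label{thm_Evertse}
Let $S$ be a finite set of primes and let $n\geq1$. There are only finitely
many tuples of non-zero integers $x_0,\dots,x_n$ with greatest common divisor
$1$ and sum $0$, such that no proper non-empty subsum vanishes and
$$
 \prod_{j=0}^n\Bigl(|x_j|\prod_{p\in S}|x_j|_p\Bigr)\leq\max_j|x_j|^{3/4}.
$$
\end{theorem}

\begin{lemma}\label{lem_gap}
If $a\in\Z^b$ is non-zero and $|a|$ is slow, then $|w(a)|\geq\sqrt L$.
\end{lemma}

\begin{proof}
Put $x_i=a_iL_i$ and $x_0=-w(a)$, and suppose that $|x_0|<\sqrt L$. Discard the
zero terms of the equation $x_0+\dots+x_b=0$. Choose a minimal non-empty
vanishing subsum, indexed by $I$. Let $d$ be the greatest common divisor of its
terms, and let $H=\max_{i\in I}|x_i|/d$. Let $S$ be the set of prime factors of
$q_1\cdots q_b$. Denote by $\Omega$ the product in Theorem~\ref{thm_Evertse}
for the tuple $(x_i/d)_{i\in I}$.

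Suppose $0\notin I$. Then $\Omega\leq|a|^b$, and $I$ contains two indices
$i\neq j$. The vectors of prime exponents of $q_i$ and $q_j$ are linearly
independent. So some prime occurs in $L_i/L_j$ with an exponent of absolute
value at least $c(k_i+k_j)$. It follows that $H\geq L^c/|a|$.

Suppose $0\in I$. Then $d\leq\sqrt L$ and $H\geq L/d\geq\sqrt L$. Moreover
$|x_0|/d\leq\sqrt{L/d}\leq\sqrt H$, so $\Omega\leq|a|^b\sqrt H$.

In both cases $H\geq L^c$ and $\Omega\leq H^{3/4}$ for almost all $\nu$. This
contradicts Theorem~\ref{thm_Evertse}.
\end{proof}

Next we bound Taylor coefficients. Removing the poles by an infinite product is
a standard device, see~\cite{BBC15}.

\begin{lemma}\label{lem_coeff}
The coefficients of all the $A_i$ and $\ff_i$ lie in a number field $K$. There
are a series $\Pi\in K[[U]]$ with constant term $1$ and a constant $C$ with the
following property. Let $D\geq1$ and $N\geq2$ be integers, and let
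$P\in\Z[U,X_1,\dots,X_t]$ have degree at most $D$. Then the coefficients of the
terms of degree at most $N$ in $\Pi^DP(U,g(U))$ have house at most
$\|P\|N^{CD}$. They have a common denominator at most $N^{CD}$, which depends
only on $N$ and $D$.
\end{lemma}

\begin{proof}
Call a series over a number field \emph{tame} if, for some constant $C$ and all
$N\geq2$, its coefficients of degree at most $N$ have house at most $N^C$ and a
common denominator at most $N^C$. A coefficient of degree at most $N$ in a
product of $D$ series is a sum of at most $(N+1)^{bD}$ products of coefficients
of the factors. So it suffices to find $\Pi$ such that $\Pi$ and the entries of
$\Pi g$ are tame. For the same reason, a product of tame series is tame.

Write $A_i=B/(z^l\beta)$, where $l\geq0$, $B$ is a polynomial matrix, and
$\beta$ is a polynomial with $\beta(0)=1$. Put
$\Pi_i(z)=\prod_{k\geq0}\beta(z^{q_i^k})$. The vector
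$\underline h=(\Pi_i,\Pi_i\ff_i)$ satisfies
$$
 z^l\,\underline h(z)=
 \begin{pmatrix}z^l\beta(z)&0\\0&B(z)\end{pmatrix}\underline h(z^{q_i}).
$$
For $n>2l$, this expresses the $n$-th coefficient of $\underline h$ as a linear
combination of boundedly many coefficients of index at most
$(n+l)/q_i\leq3n/4$, with multipliers from a fixed finite set. So the
coefficients lie in a number field. The bounds for their houses and their
common denominator are multiplied by a constant when $N$ is multiplied by
$4/3$. Hence the entries of $\underline h$ are tame, and we may take
$\Pi=\Pi_1(U_1)\cdots\Pi_b(U_b)$.
\end{proof}

The series in Lemma~\ref{lem_coeff} converge in the unit polydisc, and
$\frac12\leq|\Pi(u)|\leq2$. Taking $N=|a|+2$, we see that the coefficient of
$U^a$ in $\Pi^DP(U,g(U))$ has absolute value at most
\begin{equation}\label{coeff}
 \|P\|\exp\bigl(CD(|a|+1)\bigr).
\end{equation}

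\begin{lemma}\label{lem_indep}
The tuple $(u,\xi)$ is independent.
\end{lemma}

\begin{proof}
Let $P\neq0$ satisfy $s(P)\leq D$, where $D$ is a slow integer. Consider the
monomials of degree at most $D$ in $U_i$ and in the $t_i$ chosen components of
$\ff_i(U_i)$. They form a basis of a $K$-vector space $\mathcal V_i$. By
Theorem~\ref{thm_Nishioka}, truncation after degree $CD^{m_i+1}$ is injective
on $\mathcal V_i$. The tensor product of these truncation maps is injective on
$\mathcal V_1\otimes\dots\otimes\mathcal V_b$. So $P(U,g(U))$ has a non-zero
term of degree at most $N$, for some slow integer $N$. As $\Pi(0)=1$, the same
is true of
$$
 \Pi^DP(U,g(U))=\sum_{a\in\N^b}\varphi_aU^a .
$$

Choose $a^*$ of least weight with $\varphi_{a^*}\neq0$. Then $w(a^*)\leq qNL$
and $|a^*|\leq qN$. Clearing the denominator and taking the norm, we get from
Lemma~\ref{lem_coeff} that $|\varphi_{a^*}|\geq e^{-\delta}$ with $\delta$
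slow.

Let $a\neq a^*$ and $\varphi_a\neq0$. If $|a|\leq2qN$, then
$w(a)-w(a^*)\geq\sqrt L$ by Lemma~\ref{lem_gap}. If $|a|>2qN$, then
$w(a)-w(a^*)\geq L|a|/2$. In both cases
$$
 w(a)-w(a^*)\geq\frac{\sqrt L}{2qN+1}\,(|a|+1).
$$
Since $D$ and $N$ are slow, \eqref{coeff} gives
$$
 \sum_{a\neq a^*}|\varphi_a|\,|y|^{w(a)-w(a^*)}
 \leq\sum_{a\in\N^b}\exp\bigl(-L^{1/3}(|a|+1)\bigr)\leq\tfrac12e^{-\delta}.
$$
Therefore $|P(u,\xi)|\geq2^{-D-1}e^{-\delta}|y|^{qNL}$, which is not
negligible.
\end{proof}

The functional equations link $\xi$ to the fixed numbers $\theta$. Define the
\emph{defect}
\begin{equation}\label{def_r}
 r:=t-\bigl(\rk(y,\theta)-\rk(y)\bigr).
\end{equation}

\begin{lemma}\label{lem_transfer}
There are polynomials $\Gamma_1,\dots,\Gamma_n\in\Z[z]$ with
\begin{equation}\label{Gamma}
 \deg\Gamma_j\leq CL,\qquad\|\Gamma_j\|\leq L^C,
\end{equation}
such that $\gamma=(\Gamma_1(y),\dots,\Gamma_n(y))$ has the following
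properties.
\begin{enumerate}
\item The tuple $(u,\gamma)$ is independent.
\item In the tuple $(u,\xi,\gamma)$, at least $r$ entries of $\gamma$ are tied.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A_i^{-1}=B_i/\beta_i$, where $\beta_i$ and the entries of $B_i$ lie in
$\OK[z]$ and have no common zero. As $y$ is regular, $\beta_i$ does not vanish
at any $y^{q_i^k}$. Iterating~\eqref{system}, we obtain
\begin{equation}\label{iterate}
 \beta_i^*(y)\,\ff_i(y^{L_i})=B_i^*(y)\,\ff_i(y),
\end{equation}
where
$$
 \beta_i^*(z)=\beta_i(z^{q_i^{k_i-1}})\cdots\beta_i(z^{q_i})\beta_i(z),\qquad
 B_i^*(z)=B_i(z^{q_i^{k_i-1}})\cdots B_i(z^{q_i})B_i(z).
$$
We have $|\beta_i(y^{q_i^k})|\geq c|y|^{Cq_i^k}$ for all $k$, so
$|\beta_i^*(y)|\geq e^{-CL}$.

Let $\omega$ be an integral basis of $K$. Expand all the $\beta_i^*$ and all
the entries of the $B_i^*$ in this basis. This gives a fixed number of
polynomials in $\Z[z]$. They satisfy~\eqref{Gamma}, because the products above
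have at most $C\log L$ factors. Add the polynomial $z$ to this list, and let
$\tilde\gamma$ be the tuple of values at $y$.

Consider the tuple $(u,\tilde\gamma,\omega,\theta,\xi)$. The entries of
$\omega$ are tied, being fixed algebraic numbers. By
Proposition~\ref{prop_rank}, exactly $t-r$ entries of $\theta$ are free in
$(y,\theta)$, so at most $t-r$ are free here. The entries of $\xi$ are tied by
the linear equations~\eqref{iterate}, since $\beta_i^*(y)$ is not negligible.
Hence Proposition~\ref{prop_rank} gives
$$
 \rk(u,\xi,\tilde\gamma)\leq\rk(u,\tilde\gamma,\omega,\theta,\xi)
 \leq\rk(u,\tilde\gamma)+t-r .
$$

Let $\gamma$ consist of the entries of $\tilde\gamma$ which are free in
$(u,\tilde\gamma)$, and let $n$ be their number. All entries of $u$ are free,
by Lemma~\ref{lem_indep}. So $(u,\gamma)$ is independent and
$\rk(u,\tilde\gamma)=b+n$. It follows that $\rk(u,\xi,\gamma)\leq b+t+n-r$, so
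at least $r$ entries of $(u,\xi,\gamma)$ are tied. By Lemma~\ref{lem_indep}
they all belong to $\gamma$.
\end{proof}

In the next construction, the first property of $\gamma$ gives the lower bound
for $|R(y)|$, and the second gives the upper bound.

\begin{proposition}\label{prop_R}
Assume $r\geq1$. There are constants $C_1\geq1$, $c_1>0$ and a slow integer
$\delta\geq\log L$ with the following property. Let $D,G,M$ be slow integers
such that
$$
 \delta G\leq D^r,\qquad M\geq\delta D .
$$
Then there is $R\in\Z[z]$ such that $R(y)$ is not negligible and
\begin{equation}\label{R_bounds}
 \deg R\leq C_1ML,\qquad\log\|R\|\leq\delta D,\qquad
 |R(y)|\leq\exp(-c_1GML).
\end{equation}
\end{proposition}

\begin{proof}
Take $\gamma$ from Lemma~\ref{lem_transfer}, so that $n\geq r\geq1$. Let
$\delta_1$ be the slow integer given by Lemma~\ref{lem_reduction} for
$(u,\xi,\gamma)$, and put $\delta=\delta_1^n\lceil\log L\rceil^2$. The
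constants below do not depend on $D,G,M$.

\smallskip
\emph{Reduction of the monomials in $\gamma$.}
We apply Lemma~\ref{lem_reduction} only to the monomials $\gamma^\alpha$ with
$\alpha\in\N^n$ and $|\alpha|\leq D$. Up to an error which is negligible
uniformly in $\alpha$, we get
\begin{equation}\label{reduced}
 \lambda\gamma^\alpha\approx
 \sum_{\mu\in\mathcal M}P_{\alpha\mu}(u,\xi)\,\gamma^\mu .
\end{equation}
Here $|\lambda|\geq e^{-\delta_1DL}$ and $s(P_{\alpha\mu})\leq\delta_1D$. The
set $\mathcal M\subset\N^n$ consists of the $\mu$ with $|\mu|\leq\delta_1D$ and
with $\mu_j<\delta_1$ for all tied $\gamma_j$. Hence
$$
 \#\mathcal M\leq(2\delta_1)^nD^{n-r}.
$$
Put $\Phi_{\alpha\mu}(U)=\Pi^{\delta_1D}P_{\alpha\mu}(U,g(U))\in K[[U]]$.

\smallskip
\emph{The auxiliary polynomial.}
Put $N=GM$ and $Q=qN$. Consider the slabs
\begin{align*}
 \mathcal S&=\{a\in\Z^b:\ 0\leq a_2,\dots,a_b<Q,\quad0\leq w(a)<ML_1\},\\
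 \mathcal T&=\{a\in\Z^b:\ 0\leq a_2,\dots,a_b<2Q,\quad0\leq w(a)<NL_1\},
\end{align*}
in which $a_1$ may be negative. For given $a_2,\dots,a_b$ there are exactly
$M$, respectively $N$, choices of $a_1$. Thus $\#\mathcal S=MQ^{b-1}$ and
$\#\mathcal T=2^{b-1}G\,\#\mathcal S$. With unknown integers $p_{a\alpha}$,
where $a\in\mathcal S$ and $|\alpha|\leq D$, set
$$
 P(U,Y)=\sum_{a,\alpha}p_{a\alpha}U^aY^\alpha,\qquad
 \Psi_\mu(U)=\sum_{a,\alpha}p_{a\alpha}U^a\Phi_{\alpha\mu}(U)
 \quad(\mu\in\mathcal M).
$$
We require that no $\Psi_\mu$ contain a term whose exponent has weight less
than $NL_1$.

Such an exponent has the form $a+a'$ with $a\in\mathcal S$ and $a'\in\N^b$.
Since $w(a)\geq0$, we have $L|a'|\leq w(a')<NL_1$. So $|a'|<Q$ and
$a+a'\in\mathcal T$. The ratio of the number of unknowns to the number of
equations is therefore at least
$$
 \frac{\#\mathcal S\cdot D^n/n!}{\#\mathcal T\cdot\#\mathcal M}
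 \geq\frac{c\,D^r}{G\,\delta_1^n}\geq2[K:\Q].
$$
The equations involve only coefficients of degree at most $Q\leq L$ of the
$\Phi_{\alpha\mu}$. Lemma~\ref{lem_coeff} and Siegel's lemma give a solution
$P\neq0$ with
$$
 \log\|P\|\leq C\delta_1D\log L .
$$
Define
$$
 R(z):=\sum_{a,\alpha}p_{a\alpha}\,z^{w(a)}\,
 \Gamma_1(z)^{\alpha_1}\cdots\Gamma_n(z)^{\alpha_n}.
$$
As $0\leq w(a)<ML_1$ on $\mathcal S$, this is an element of $\Z[z]$. The first
two bounds in~\eqref{R_bounds} follow from~\eqref{Gamma}.

\smallskip
\emph{Lower bound.}
We have $R(y)=P(u,\gamma)$. Multiplying $P$ by a power of $U_1$ with slow
exponent gives a non-zero small polynomial. Since $(u,\gamma)$ is independent
and $|u_1|<1$, the number $R(y)$ is not negligible.

\smallskip
\emph{Upper bound.}
Only exponents $a+a'$ of weight at least $NL_1$ contribute to $\Psi_\mu(u)$.
They satisfy $w(a+a')\geq(NL+L|a'|)/2$. By~\eqref{coeff}, and because
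$\delta_1D$ is slow,
$$
 |\Psi_\mu(u)|\leq\|P\|\,|y|^{NL/2}\sum_{a'\in\N^b}
 e^{C\delta_1D(|a'|+1)}|y|^{L|a'|/2}
 \leq L^{C\delta_1D}\,|y|^{NL/2}.
$$
Multiply~\eqref{reduced} by $p_{a\alpha}u^a$ and sum over $a$ and $\alpha$.
Since $|u^a|\leq1$ on $\mathcal S$, we find, up to a negligible error,
$$
 \lambda R(y)\approx\Pi(u)^{-\delta_1D}
 \sum_{\mu\in\mathcal M}\Psi_\mu(u)\,\gamma^\mu .
$$
Here $|\gamma^\mu|\leq L^{C\delta_1D}$, and the error is at most $|y|^{NL/2}$
because $N$ is slow. Hence
$$
 |R(y)|\leq e^{\delta_1DL}L^{C\delta_1D}\,|y|^{NL/2}\leq|y|^{NL/4},
$$
where we used $N\geq\delta D\geq\delta_1D\log L$. This is the last bound
in~\eqref{R_bounds}, with $c_1=\frac14\log(1/|y|)$.
\end{proof}

\section{Proofs of Main Theorems}\label{s_proofs}

\begin{proof}[Proof of Theorem~\ref{thm_measure}]
Suppose that the theorem is false. Then for every integer $\nu\geq1$ there is
$\sigma=\sigma(\nu)\geq2$ with the following property: for any $t$ entries
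$x_1,\dots,x_t$ of $(y,\theta)$, some non-zero integer polynomial $P$ satisfies
$$
 s(P)\leq\sigma,\qquad|P(x_1,\dots,x_t)|<\exp(-\sigma^{2\nu}).
$$
Take $L=\sigma^\nu$ in Sections~\ref{s_rank} and~\ref{s_PS}. Then $\sigma$ is
slow and $\exp(-L^2)$ is negligible. So $\rk(y,\theta)\leq t-1$, and the
defect~\eqref{def_r} satisfies
$$
 r\geq1+\rk(y).
$$
Let $C_1$, $c_1$ and $\delta$ be given by Proposition~\ref{prop_R}.

\smallskip
\emph{Case 1: $\rk(y)=0$.}
There are a slow integer $\delta_0$ and a non-zero $E\in\Z[z]$ such that
$s(E)\leq\delta_0$ and $E(y)$ is negligible. The polynomial $E$ is not
constant. Let $\eta$ be a root of $E$ nearest to $y$. Since
$|y-\eta|^{\deg E}\leq|E(y)|$, the difference $y-\eta$ is negligible.
By~\eqref{root}, $d(\eta)\leq\delta_0$ and $\mu(\eta)\leq\delta_0$.

Apply Proposition~\ref{prop_R} with
$$
 G=\delta_0\lceil\log L\rceil,\qquad D=\delta G,\qquad M=\delta D .
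$$
The difference $R(y)-R(\eta)$ is negligible and $R(y)$ is not. So
$$
 0<|R(\eta)|\leq2\exp(-c_1GML).
$$
On the other hand, \eqref{Liouville} gives
$\log|R(\eta)|\geq-(C_1+1)\delta_0ML$. This is a contradiction, since
$G/\delta_0$ tends to infinity.

\smallskip
\emph{Case 2: $\rk(y)=1$.}
Now $r\geq2$, so Proposition~\ref{prop_R} applies with $D=\delta^3$,
$G=\delta^5$ and any slow integer $M\geq\delta^4$. Put
$$
 h=\delta^4,\qquad M_j=2^jh,\qquad\Delta_j=C_1M_jL .
$$
Let $R_0$ be the polynomial obtained for $M=M_0$. As $R_0(y)$ is not
negligible, there is a slow $\delta'\geq1$ such that
\begin{equation}\label{R0}
 |R_0(y)|>e^{-\delta'L}.
\end{equation}
Let $J$ be the least integer with $2^J\geq3\delta'$. Then $M_J$ is slow.

For almost all $\nu$, there are non-zero $R_1,\dots,R_J\in\Z[z]$ such that
$$
 \deg R_j\leq\Delta_j,\qquad\log\|R_j\|\leq h,\qquad
 |R_j(y)|\leq\exp\Bigl(-\frac{c_1\delta}{C_1}\,h\Delta_j\Bigr)
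 \qquad(0\leq j\leq J).
$$
Indeed, otherwise we could choose, for almost all $\nu$, an index
$j(\nu)\leq J$ for which no such polynomial exists. The slow integer
$M=M_{j(\nu)}$ would then contradict Proposition~\ref{prop_R}.

Since $\delta\geq\log L$ and $\Delta_J\leq L^2$, we have
$c_1\delta/C_1\geq C_0(y)$ and $h\geq\max(1,\log\Delta_J)$. So
Proposition~\ref{prop_Gelfond} applies, and gives
$$
 |R_0(y)|\leq\exp(2h-\Delta_J)\leq\exp(2h-3\delta'hL)\leq e^{-\delta'L}.
$$
This contradicts~\eqref{R0} and completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Apply Theorem~\ref{thm_measure} with $\sigma=2,3,4,\dots$. Some choice of $t$
entries occurs for infinitely many $\sigma$. No non-zero integer polynomial
vanishes at these $t$ numbers, so they are algebraically independent.
\end{proof}

\end{document}
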